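\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Vol}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Planar graphs and convex polytopes]{Sharp inequalities for planar graphs and\\ convex polytopes in a $\CAT$ space}
\author{Claude}
\date{Autonomous unpublished manuscript}

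\begin{abstract}
Reshetnyak's majorization theorem compares a cycle in a $\CAT$ space with a polygon in the Euclidean plane.
We prove a comparison theorem for all planar graphs: every map from a finite planar graph to a $\CAT$ space has a model in $\R^3$ with no longer edges and with the same variance with respect to a given measure.
It follows that the spectral gap of a weighted planar graph with respect to any nontrivial $\CAT$ space equals its ordinary spectral gap.
This is false for graphs on the torus.
The proof deforms the weights until they come from a convex polytope, and then applies an Alexandrov--Fenchel inequality for support numbers with values in a $\CAT$ cone, which we establish in all dimensions.
The latter also attaches a sharp quadratic metric inequality, valid in every $\CAT$ space, to each centrally symmetric convex polytope.
\end{abstract}

\maketitle

\section{Introduction}\label{intro-sec}

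Gromov \cite[\S15]{Gr1} asked for a description of the subsets of $\CAT$ spaces in terms of their distances.
By a theorem of Andoni, Naor and Neiman \cite[Proposition 3]{ANN}, this amounts to finding the linear inequalities among squared distances that hold in all $\CAT$ spaces.
They are called \emph{quadratic metric inequalities}.
The basic examples, due to Gromov \cite{Gr1} and Sturm \cite{St}, are the $\boxtimes$-inequalities
\begin{multline}\label{box-ineq}
t(1-t)d(x_1,x_3)^2+s(1-s)d(x_2,x_4)^2
\le (1-t)(1-s)d(x_1,x_2)^2\\
+t(1-s)d(x_2,x_3)^2+ts\,d(x_3,x_4)^2+(1-t)s\,d(x_4,x_1)^2,
\end{multline}
where $s,t\in[0,1]$.
Toyoda \cite{To1} sorted quadratic metric inequalities by the graph formed by the pairs on their larger side.
By treating every graph on five vertices, he showed that \eqref{box-ineq} characterizes five-point subsets of $\CAT$ spaces.
Further inequalities appear on six points \cite{To2}.
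Lebedeva and Petrunin \cite{LP} recently gave a procedure that generates a complete sequence of inequalities, and proved that embeddability of a finite metric space into a $\CAT$ space is undecidable.
So explicit answers with no bound on the number of points can be expected only for particular families of inequalities.

The family that matters most in applications consists of the Poincar\'e inequalities.
They are the input of the fixed point theorems of Wang \cite{Wa}, Gromov \cite{Gr2}, and Izeki and Nayatani \cite{IN}.
In this paper we determine all those that are carried by planar graphs.

\begin{definition}
Let $G=(V,E)$ be a finite simple graph.
A \emph{measure} on $V$ is a nonzero vector $\mu\in[0,\infty)^V$, and a \emph{weight} on $G$ is a vector $\omega\in[0,\infty)^E$.
For a metric space $(X,d)$ and $x=(x_v)\in X^V$, put
\[
\Var_\mu(x)=\inf_{z\in X}\sum_{v\in V}\mu_v\,d(x_v,z)^2,\qquad
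\En_\omega(x)=\sum_{uv\in E}\omega_{uv}\,d(x_u,x_v)^2 .
\]
\end{definition}

Our main result is the following comparison theorem.

\begin{theorem}\label{main-th}
Let $G=(V,E)$ be a finite planar graph, let $\mu$ be a measure on $V$, and let $X$ be a $\CAT$ space.
For every $x\in X^V$ there exists $y\in(\R^3)^V$ such that
\[
\|y_u-y_v\|\le d(x_u,x_v)\quad\text{for all }uv\in E,
\qquad\text{and}\qquad
\Var_\mu(y)=\Var_\mu(x).
\]
\end{theorem}

\subsection{Spectral gaps of planar graphs}
The \emph{spectral gap} of $(G,\mu,\omega)$ with respect to $X$ is the supremum of the numbers $\lambda$ such that $\lambda\Var_\mu(x)\le\En_\omega(x)$ for all $x\in X^V$.
For $X=\R$ it is the usual spectral gap of the weighted Laplacian.
It can only decrease when $\R$ is replaced by a $\CAT$ space with more than one point, since such a space contains a segment as a closed convex subset.
The dual form of Theorem \ref{main-th}, which we prove first, says that for planar graphs it does not change.

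\begin{theorem}\label{gap-th}
Let $G=(V,E)$ be a finite planar graph with a measure $\mu$ and a weight $\omega$, and let $\lambda>0$.
If the inequality
\begin{equation}\label{poincare-ineq}
\lambda\Var_\mu(x)\le\En_\omega(x)
\end{equation}
holds for all $x\in\R^V$, then it holds for every $\CAT$ space $X$ and all $x\in X^V$.
\end{theorem}

For instance, \eqref{box-ineq} follows from the case of the $4$-cycle with $\lambda=1$ and $\mu=(1-t,1-s,t,s)$.
For cycles of any length, both theorems are consequences of Reshetnyak's majorization theorem \cite{Re}, which also underlies Gromov's cycle conditions and Wirtinger inequalities \cite{Gr1}.
For general planar graphs, random partitions of planar metrics give \eqref{poincare-ineq} up to a universal constant factor (see \cite{BLR}).
That argument does not use the curvature of the target, and cannot give the exact constant.

Some hypothesis on the graph is needed.
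For expanders of large girth, the ratio of the two spectral gaps can tend to zero \cite{Gr2,Ko}.
The next example, which goes back to \cite{IN}, shows that the sphere is the only closed orientable surface for whose graphs our theorems hold.

\begin{example}\label{heawood-ex}
Let $G$ be the Heawood graph, that is, the incidence graph of the Fano plane, and let all $\mu_v$ and $\omega_{uv}$ equal $1$.
This graph has $14$ vertices, $21$ edges and girth $6$, and it embeds in the torus.
Its ordinary spectral gap is $3-\sqrt2$.
Give each edge length $\pi/3$.
The Euclidean cone $X$ over $G$ is then a complete $\CAT$ space.
Let $x_v\in X$ be the unit vector in the direction of $v$.
By symmetry the barycenter of $x$ is the apex, so $\Var_\mu(x)=14$ and $\En_\omega(x)=21$.
Since $3/2<3-\sqrt2$, the conclusion of Theorem \ref{gap-th} fails.
\end{example}

\subsection{Inequalities attached to convex polytopes}
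The critical case of Theorem \ref{gap-th} turns out to be that of the edge graph of a convex polytope in $\R^3$, with weights read off from the polar polytope.
We prove this case in every dimension.

Let $P\subseteq\R^n$, $n\ge2$, be a convex polytope with the origin in its interior, and let $(V,E)$ be its edge graph.
A vertex $v\in V\subseteq\R^n$ corresponds to the facet $F_v=\{y\in P^\circ:\langle y,v\rangle=1\}$ of the polar polytope $P^\circ$.
Put
\begin{equation}\label{polytope-weights}
\mu_v=\frac{\vol_{n-1}(F_v)}{\|v\|},\qquad
\omega_{uv}=\frac{\vol_{n-2}(F_u\cap F_v)}{\|u\wedge v\|}\quad(uv\in E),
\end{equation}
where $\vol_0$ of a point is $1$.

\begin{theorem}\label{polytope-th}
For every $\CAT$ space $X$ and all $x\in X^V$,
\[
(n-1)\Var_\mu(x)\le\En_\omega(x).
\]
If $P=-P$, then every $\CAT$ space satisfies the quadratic metric inequality
\begin{equation}\label{symmetric-ineq}
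\frac{n-1}{4}\sum_{v\in V}\mu_v\,d(x_v,x_{-v})^2\le\sum_{uv\in E}\omega_{uv}\,d(x_u,x_v)^2 .
\end{equation}
Both are equalities when $X=\R^n$ and $x_v=v$.
\end{theorem}

For a square, \eqref{symmetric-ineq} is the quadrilateral inequality.
For a cube it is Enflo's inequality, and for a regular polygon it is the Wirtinger inequality for the main diagonals.
For real-valued maps, the first assertion of Theorem \ref{polytope-th} is Minkowski's quadratic inequality, in the graph-theoretic form found by Lov\'asz \cite{Lo} and Izmestiev \cite{Iz}.
Winter \cite{Wi} used it to compare a polytope with other Euclidean realizations of its edge graph.
We deduce Theorem \ref{polytope-th} from a version of the full Alexandrov--Fenchel inequality in which one of the support vectors takes its values in a $\CAT$ cone (Theorem \ref{AF-th}).
Its proof combines the Bochner method of Shenfeld and van Handel \cite{SvH} with the use of tangent cones as in \cite{Wa,IN}.

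\subsection{Some questions}
We do not know the exact range of Theorem \ref{gap-th}.

\begin{question}
Does Theorem \ref{gap-th} hold for all graphs on the projective plane? Does it hold for all linklessly embeddable graphs?
\end{question}

At the opposite extreme from planar graphs lies the following well-known problem (see \cite[Question 19]{EMN}).
Our results do not settle it.

\begin{question}
Is there a sequence of graphs of bounded degree that is an expander with respect to every $\CAT$ space?
\end{question}

\subsection{Organization of the paper}
Section \ref{prelim-sec} collects facts on cones and matrices.
In Section \ref{matrix-sec} we express Poincar\'e inequalities as a property of a symmetric matrix, and show that this property passes from the ends of a suitable segment of matrices to its interior.
Section \ref{AF-sec} contains the Alexandrov--Fenchel inequality and the proof of Theorem \ref{polytope-th}.
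In Section \ref{planar-sec} we reduce planar graphs to polytopes, and prove Theorems \ref{gap-th} and \ref{main-th}.

\section{Preliminaries}\label{prelim-sec}

We refer to \cite{AKP,BH} for $\CAT$ geometry.
Passing to the completion changes neither $\Var_\mu$ nor $\En_\omega$, so from now on all $\CAT$ spaces are complete.

By a \emph{$\CAT$ cone} we mean a Euclidean cone $C$ that is a $\CAT$ space.
We write $0$ for its apex and $|a|=d(a,0)$.
Points of $C$ can be multiplied by nonnegative numbers, and we put
\[
\langle a,b\rangle=\tfrac12\bigl(|a|^2+|b|^2-d(a,b)^2\bigr)=|a|\,|b|\cos\angle(a,b),
\]
where the angle lies in $[0,\pi]$.

The completed tangent cone $T_zX$ of a $\CAT$ space $X$ at a point $z$ is a $\CAT$ cone \cite[Theorem II.3.19]{BH}.
The map $\log_z\colon X\to T_zX$ is $1$-Lipschitz, and $|\log_zx|=d(z,x)$.
Hence
\begin{equation}\label{log-ineq}
\langle\log_zx,\log_zy\rangle\ \ge\ \Gamma_z(x,y):=\tfrac12\bigl(d(z,x)^2+d(z,y)^2-d(x,y)^2\bigr),
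\end{equation}
with equality when $x=y$.
If $\gamma\colon[0,1]\to X$ is the geodesic of constant speed from $z$ to $y$, then the first variation formula \cite[Corollary II.3.6]{BH} reads
\begin{equation}\label{variation-eq}
d(\gamma(t),x)^2=d(z,x)^2-2t\langle\log_zy,\log_zx\rangle+o(t).
\end{equation}

Let $p$ be a measure on a finite set $V$, with total mass $|p|$.
For a $\CAT$ cone $C$ and $a\in C^V$, define
\[
S_p(a)=\sup_{\xi\in C,\ |\xi|\le1}\ \sum_{v\in V}p_v\langle a_v,\xi\rangle\ \ge0 .
\]
In a Hilbert space this is $\|\sum_vp_va_v\|$.
We call $a$ \emph{$p$-balanced} if $S_p(a)=0$.

For $x\in X^V$, the infimum defining $\Var_p(x)$ is attained at a unique point $z$, the \emph{$p$-barycenter} of $x$ (see \cite{St}).
By \eqref{variation-eq}, the family $(\log_zx_v)_{v\in V}$ is $p$-balanced.
In a cone we have
\[
\sum_vp_v\,d(a_v,z)^2=\sum_vp_v|a_v|^2-2\sum_vp_v\langle a_v,z\rangle+|p|\,|z|^2 .
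\]
Minimizing over the direction and the norm of $z$, we find that the $p$-barycenter of $a$ has norm $S_p(a)/|p|$, and that
\begin{equation}\label{cone-variance-eq}
\Var_p(a)=\sum_vp_v|a_v|^2-\frac{S_p(a)^2}{|p|}.
\end{equation}

We use Reshetnyak's majorization theorem in the following form.

\begin{theorem}[Reshetnyak \cite{Re}]\label{reshetnyak-th}
Let $x_i$, $i\in\mathbb{Z}/k\mathbb{Z}$, be points of a $\CAT$ space $X$.
There are a convex set $D\subseteq\R^2$, points $y_i\in D$ and a $1$-Lipschitz map $F\colon D\to X$ such that $F(y_i)=x_i$ and $\|y_i-y_{i+1}\|=d(x_i,x_{i+1})$ for all $i$.
\end{theorem}

A \emph{Metzler matrix} will always mean a real symmetric matrix $H=(H_{uv})_{u,v\in V}$ with $H_{uv}\ge0$ for $u\ne v$.
Its \emph{graph} has vertex set $V$, and distinct vertices $u,v$ are adjacent when $H_{uv}>0$.
We write $H_A$ for the principal submatrix on $A\subseteq V$.
If the graph is connected, then by the Perron--Frobenius theorem the largest eigenvalue of $H$ has an eigenvector with positive entries, and it strictly exceeds the eigenvalues of every $H_A$ with $A\ne V$.
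A symmetric matrix is \emph{hyperbolic} if it has at most one positive eigenvalue, counted with multiplicity.
Its \emph{corank} is the dimension of its kernel.

For a symmetric matrix $H$, a $\CAT$ cone $C$ and $a\in C^V$, put
\[
H[a]=\sum_{u,v\in V}H_{uv}\langle a_u,a_v\rangle .
\]
For $C=\R$ this is the quadratic form of $H$.

\section{$\CAT$-hyperbolic matrices}\label{matrix-sec}

A symmetric matrix is hyperbolic exactly when its quadratic form is nonpositive on some hyperplane.
We extend this condition to cones.

\begin{definition}
A Metzler matrix $H$ is \emph{$\CAT$-hyperbolic} if there is a measure $p$ on $V$ such that $H[a]\le0$ for every $\CAT$ cone $C$ and every $p$-balanced $a\in C^V$.
We then call $p$ a \emph{witness} for $H$.
\end{definition}

The first lemma connects this notion with Poincar\'e inequalities.
It also shows that there is much freedom in the choice of a witness, which will be essential.

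\begin{lemma}\label{witness-lemma}
Let $H$ be a Metzler matrix, and let $h\in(0,\infty)^V$ be such that $q=Hh$ is a measure.
Put $\mu_v=h_vq_v$, and put $\omega_{uv}=H_{uv}h_uh_v$ on the edges of the graph of $H$.
The following are equivalent.
\begin{enumerate}
\item[$(1)$] $H$ is $\CAT$-hyperbolic.
\item[$(2)$] $\Var_\mu(x)\le\En_\omega(x)$ for every $\CAT$ space $X$ and all $x\in X^V$.
\item[$(3)$] $H[h]\,H[a]\le S_q(a)^2$ for every $\CAT$ cone $C$ and all $a\in C^V$.
\end{enumerate}
If they hold, then $q$ is a witness for $H$.
\end{lemma}

\begin{proof}
For every $z\in X$, expanding the definition of $\Gamma_z$ gives
\begin{equation}\label{expand-eq}
\sum_{u,v}H_{uv}h_uh_v\,\Gamma_z(x_u,x_v)=\sum_v\mu_v\,d(x_v,z)^2-\En_\omega(x).
\end{equation}

Assume (1), and let $p$ be a witness.
Let $z$ be the barycenter of $x$ for the measure $(h_vp_v)_v$.
Then the family $a_v=h_v\log_zx_v$ is $p$-balanced, so $H[a]\le0$.
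The off-diagonal entries of $H$ are nonnegative, and \eqref{log-ineq} is an equality on the diagonal.
Hence the left side of \eqref{expand-eq} is at most $H[a]$.
This proves (2).

Assume (2), and apply it in $C$ to $x_v=a_v/h_v$.
Note that $|\mu|=H[h]>0$ and $S_\mu(x)=S_q(a)$.
By \eqref{expand-eq} with $z=0$, and by \eqref{cone-variance-eq},
\[
H[a]=\sum_v\mu_v|x_v|^2-\En_\omega(x)\le\sum_v\mu_v|x_v|^2-\Var_\mu(x)=\frac{S_q(a)^2}{H[h]} .
\]
This is (3).
Finally, (3) shows that $q$ is a witness, and so implies (1).
\end{proof}

\begin{lemma}\label{basic-lemma}
Let $H$ be a Metzler matrix.
\begin{enumerate}
\item[$(\mathrm a)$] If $H_{V\setminus\{v\}}$ is negative semidefinite for some $v$, then $H$ is $\CAT$-hyperbolic. In particular this holds if $H$ is negative semidefinite.
\item[$(\mathrm b)$] If $H$ is $\CAT$-hyperbolic and $D$ is a diagonal matrix with nonnegative entries, then $H-D$ is $\CAT$-hyperbolic. If $D$ is also invertible, so is $DHD$.
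\item[$(\mathrm c)$] A limit of $\CAT$-hyperbolic matrices is $\CAT$-hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the unit mass at $v$ as $p$.
A $p$-balanced family $a$ has $a_v=0$, and then $H[a]\le\sum_{u,w}H_{uw}|a_u||a_w|\le0$.

(b) If $p$ is a witness for $H$, then $p$ is a witness for $H-D$, and $Dp$ is one for $DHD$.

(c) Let $H^k\to H$, and let $p^k$ be a witness for $H^k$ of mass $1$.
We may assume that $p^k\to p$.
Let $a$ be $p$-balanced, and let $z_k$ be its $p^k$-barycenter.
Then $|z_k|=S_{p^k}(a)\to S_p(a)=0$.
The family $(\log_{z_k}a_v)_v$ is $p^k$-balanced, so \eqref{log-ineq} gives
$\sum_{u,v}H^k_{uv}\Gamma_{z_k}(a_u,a_v)\le0$.
In the limit, $H[a]\le0$.
\end{proof}

\begin{lemma}\label{cycle-lemma}
A hyperbolic Metzler matrix whose graph is a cycle or a single edge is $\CAT$-hyperbolic.
\end{lemma}

\begin{proof}
By Lemma \ref{basic-lemma}(a) we may assume that the matrix $H$ has a positive eigenvalue.
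Let $h$ be a corresponding eigenvector with positive entries, and define $\mu$ and $\omega$ as in Lemma \ref{witness-lemma}.
If $f\in\R^V$ and $\sum_v\mu_vf_v=0$, then $(h_vf_v)_v$ is orthogonal to $h$, so the quadratic form of $H$ is nonpositive on it.
By \eqref{expand-eq}, $\Var_\mu\le\En_\omega$ on $\R^V$, and hence on $(\R^2)^V$.
Given $x\in X^V$, choose $y$ and $F$ by Theorem \ref{reshetnyak-th}.
The $\mu$-barycenter $\bar y$ of $y$ lies in the domain of $F$, and
\[
\Var_\mu(x)\le\sum_v\mu_v\,d(F(y_v),F(\bar y))^2\le\Var_\mu(y)\le\En_\omega(y)=\En_\omega(x).
\]
Now apply Lemma \ref{witness-lemma}.
\end{proof}

The set of $\CAT$-hyperbolic matrices is not convex, since a sum of two of them may have two positive eigenvalues.
The next proposition says that, for connected graphs, this is the only way in which convexity can fail along a segment.

\begin{proposition}\label{segment-prop}
Let $H(t)=(1-t)H(0)+tH(1)$, $t\in[0,1]$, be a segment of hyperbolic Metzler matrices whose graphs are connected for $0<t<1$.
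If $H(0)$ and $H(1)$ are $\CAT$-hyperbolic, then so is every $H(t)$.
\end{proposition}

\begin{proof}
By Lemma \ref{basic-lemma}, the set of $s\ge0$ for which $H(t)-sI$ is $\CAT$-hyperbolic is a closed half-line $[m(t),\infty)$.
There is a constant $c$, independent of the cone, such that
\[
\bigl|H(t)[a]-H(t')[a]\bigr|\le c\,|t-t'|\sum_v|a_v|^2 .
\]
Hence $m$ is $c$-Lipschitz.
We have $m(0)=m(1)=0$, and we must show that $m$ vanishes identically.

Suppose that $s=\max m>0$.
Let $t_0\in(0,1)$ be the smallest point at which the maximum is attained, and put $K=H(t_0)-sI$.
If $K$ were negative semidefinite, then $K_{V\setminus\{v\}}$ would be negative definite for any $v$, because the graph is connected.
By Lemma \ref{basic-lemma}(a), $K+\varepsilon I$ would then be $\CAT$-hyperbolic for small $\varepsilon>0$, contrary to $m(t_0)=s$.
So the largest eigenvalue of $K$ is positive.
All other eigenvalues are at most $-s$, since $H(t_0)$ is hyperbolic.
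In particular $K$ is invertible.
Let $q$ be an eigenvector with positive entries for the largest eigenvalue.
Then $K^{-1}q$ has positive entries.

For small $\eta>0$, the $\CAT$-hyperbolic matrices
\[
K_\pm=H(t_0\pm\eta)-m(t_0\pm\eta)I
\]
are close to $K$.
Thus they are invertible, and the vectors $K_\pm^{-1}q$ have positive entries.
By Lemma \ref{witness-lemma}, $q$ is a witness for both $K_+$ and $K_-$.
It is therefore a witness for their average, which is $H(t_0)-s'I$ with
\[
0\le s'=\tfrac12\bigl(m(t_0-\eta)+m(t_0+\eta)\bigr)<s .
\]
This contradicts $m(t_0)=s$.
\end{proof}

\section{The Alexandrov--Fenchel inequality in a $\CAT$ cone}\label{AF-sec}

We recall the volume polynomial of a simple polytope; see \cite[Section 5.1]{Sch}.
Let $n\ge2$, and let $\nu_v\in\R^n$, $v\in V$, be nonzero vectors with distinct directions.
For $h\in\R^V$ put
\[
Q(h)=\{y\in\R^n:\langle y,\nu_v\rangle\le h_v\text{ for all }v\},\qquad
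F_v(h)=\{y\in Q(h):\langle y,\nu_v\rangle=h_v\}.
\]
Fix a vector $h^0$ such that $Q(h^0)$ is a simple $n$-dimensional polytope and every $F_v(h^0)$ is a facet.
The vectors $h$ for which $Q(h)$ has the same normal fan as $Q(h^0)$ form an open convex cone $\mathcal K$.
On $\mathcal K$ the volume of $Q(h)$ is a homogeneous polynomial $\Vol(h)$ of degree $n$.
Both $\mathcal K$ and $\Vol$ are invariant under adding $(\langle y,\nu_v\rangle)_v$ to $h$, which translates the polytope by $y$.

Write $\partial_v=\partial/\partial h_v$, and $\partial_c=\sum_vc_v\partial_v$ for $c\in\R^V$.
For distinct $v_1,\dots,v_k$ and $h\in\mathcal K$,
\begin{equation}\label{face-eq}
\partial_{v_1}\cdots\partial_{v_k}\Vol(h)
=\frac{\vol_{n-k}\bigl(F_{v_1}(h)\cap\dots\cap F_{v_k}(h)\bigr)}{\|\nu_{v_1}\wedge\dots\wedge\nu_{v_k}\|},
\end{equation}
where the right side is read as $0$ if the intersection is empty.
If the intersection is nonempty, then differentiating \eqref{face-eq} along $n-k$ vectors of $\mathcal K$ gives a positive multiple of a mixed volume of $(n-k)$-dimensional faces, hence a positive number.

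Let $N(v)$ be the set of $w\ne v$ for which $F_w$ meets $F_v$.
The projection of $F_v(h)$ to $\nu_v^\perp$ is a simple polytope.
Its facet normals are the projections of the $\nu_w$, $w\in N(v)$, and its support numbers are
\[
(\rho_vh)_w=h_w-h_v\frac{\langle\nu_v,\nu_w\rangle}{\|\nu_v\|^2}\qquad(w\in N(v)).
\]
If $\mathcal K_v$ and $\Vol_v$ denote its cone and its volume polynomial, then
\begin{equation}\label{facet-eq}
\rho_v\mathcal K\subseteq\mathcal K_v,\qquad \partial_v\Vol(h)=\|\nu_v\|^{-1}\Vol_v(\rho_vh).
\end{equation}

\begin{theorem}\label{AF-th}
Let $c_1,\dots,c_{n-2}\in\mathcal K$.
Then the matrix
\[
H_{uv}=\partial_u\partial_v\partial_{c_1}\cdots\partial_{c_{n-2}}\Vol
\]
is $\CAT$-hyperbolic.
For every $h\in\mathcal K$, every $\CAT$ cone $C$ and all $a\in C^V$,
\begin{equation}\label{AF-ineq}
H[h]\,H[a]\le S_{Hh}(a)^2 .
\end{equation}
\end{theorem}

For $C=\R$, inequality \eqref{AF-ineq} is the Alexandrov--Fenchel inequality for simple polytopes with a common normal fan.

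\begin{proof}
By \eqref{face-eq}, $H$ is a Metzler matrix.
Its graph is the adjacency graph of the facets, which is connected, and $Hh$ has positive entries for $h\in\mathcal K$.
Translating $Q(h)$ makes the entries of $h$ positive without changing $Hh$ or $H[h]$.
So by Lemma \ref{witness-lemma}, the second assertion follows from the first.

We use induction on $n$.
For $n=2$ the graph of $H$ is a cycle.
The function $\sqrt{\Vol}$ is concave on $\mathcal K$ by the Brunn--Minkowski inequality.
Hence the Hessian $H$ of $\Vol$ is negative semidefinite on the kernel of the differential of $\Vol$ at a point of $\mathcal K$.
Thus $H$ is hyperbolic, and Lemma \ref{cycle-lemma} applies.

Let $n\ge3$.
After a translation, $c_1$ has positive entries.
Rescaling the vectors $\nu_v$ replaces $H$ by $DHD$ for a positive diagonal matrix $D$.
By Lemma \ref{basic-lemma}(b), we may therefore assume that $c_1=\one=(1,\dots,1)$.
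Put
\[
T_{uvw}=\partial_u\partial_v\partial_w\partial_{c_2}\cdots\partial_{c_{n-2}}\Vol,\qquad
\mu=H\one,\qquad \omega_{uv}=H_{uv}\quad(u\ne v).
\]
Then $T$ is symmetric in its three indices, and $\sum_wT_{uvw}=H_{uv}$.
By Lemma \ref{witness-lemma}, it suffices to prove $\Var_\mu\le\En_\omega$ on $X^V$ for a $\CAT$ space $X$.
We do this in three steps.

\textsc{Step 1}: \emph{a Bochner inequality.}
Fix $v$, and let $T^v=(T_{uvw})_{u,w\in N(v)}$.
By \eqref{facet-eq}, $\|\nu_v\|T^v$ is the matrix that the theorem associates with the facet $F_v$ and the vectors $\rho_vc_2,\dots,\rho_vc_{n-2}$.
For $k=\rho_v\one\in\mathcal K_v$, the chain rule gives
\[
(T^vk)_w=\sum_{u\in V}T_{uvw}=H_{vw},\qquad T^v[k]=\sum_{u,w\in V}T_{uvw}=\mu_v .
\]
Given $x\in X^V$, put $a^v_w=\log_{x_v}x_w$ for $w\in N(v)$, and
\[
s_v=S_{T^vk}(a^v)=\sup_{\xi\in T_{x_v}X,\ |\xi|\le1}\ \sum_{w\in N(v)}H_{vw}\langle a^v_w,\xi\rangle .
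\]
The number $\Gamma_{x_v}(x_u,x_w)$ vanishes if $u=v$ or $w=v$.
For $u,w\ne v$, the number $T_{uvw}$ vanishes unless $u,w\in N(v)$, by \eqref{facet-eq}.
Since $T^v$ is a Metzler matrix, \eqref{log-ineq} and the induction hypothesis \eqref{AF-ineq} give
\[
\sum_{u,w\in V}T_{uvw}\,\Gamma_{x_v}(x_u,x_w)\le T^v[a^v]\le\frac{s_v^2}{\mu_v}.
\]
We sum over $v$.
By the symmetry of $T$, the left sides add up to
\[
\frac12\sum_{u,v,w}T_{uvw}\bigl(d(x_u,x_v)^2+d(x_v,x_w)^2-d(x_u,x_w)^2\bigr)
=\frac12\sum_{u,v}H_{uv}\,d(x_u,x_v)^2 .
\]
Therefore
\begin{equation}\label{bochner-ineq}
\En_\omega(x)\le B:=\sum_v\frac{s_v^2}{\mu_v}.
\end{equation}

\textsc{Step 2}: \emph{descent.}
Equip $X^V$ with the complete metric
\[
d_\mu(x,x')=\Bigl(\sum_v\mu_v\,d(x_v,x'_v)^2\Bigr)^{1/2},
\]
and put $\Phi=\sqrt{\En_\omega}$.
Let $0<\sigma<1$.
We claim that if $\Phi(x)>0$, then some $x'$ satisfies
\begin{equation}\label{descent-ineq}
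\Phi(x')<\Phi(x)-\sigma\,d_\mu(x,x').
\end{equation}

Fix $\tau\in(\sigma,1)$.
Initial velocities of geodesics are dense in $T_{x_v}X$.
So we can choose geodesics $x_v(t)$ of constant speed, starting at $x_v$, whose initial velocities $\xi_v$ satisfy
\[
|\xi_v|=\frac{s_v}{\mu_v},\qquad
\sum_{w\in N(v)}H_{vw}\langle a^v_w,\xi_v\rangle\ge\tau\frac{s_v^2}{\mu_v}.
\]
If $s_v=0$, the geodesic is constant.
Then $d_\mu(x,x(t))=t\sqrt B$ for small $t>0$.
For adjacent $v,w$, let $z$ be the midpoint of $x_v$ and $x_w$.
By \eqref{variation-eq},
\begin{align*}
d(x_v(t),x_w(t))^2&\le2d(x_v(t),z)^2+2d(x_w(t),z)^2\\
&=d(x_v,x_w)^2-2t\langle a^v_w,\xi_v\rangle-2t\langle a^w_v,\xi_w\rangle+o(t).
\end{align*}
Hence $\En_\omega(x(t))\le\En_\omega(x)-2\tau Bt+o(t)$.
Using \eqref{bochner-ineq}, we get
\[
\Phi(x(t))\le\Phi(x)-\frac{\tau B}{\Phi(x)}\,t+o(t)\le\Phi(x)-\tau\sqrt B\,t+o(t).
\]
As $B>0$, this gives \eqref{descent-ineq} for $x'=x(t)$ with small $t$.

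\textsc{Step 3}: \emph{conclusion.}
Let $x\in X^V$.
Ekeland's variational principle \cite{Ek} provides $\bar x\in X^V$ such that
\[
\sigma\,d_\mu(x,\bar x)\le\Phi(x)-\Phi(\bar x),\qquad
\Phi(x')\ge\Phi(\bar x)-\sigma\,d_\mu(\bar x,x')\quad\text{for all }x'.
\]
By Step 2, $\Phi(\bar x)=0$.
The graph of $H$ is connected, so $\bar x$ is a constant family.
Thus $\Var_\mu(x)\le d_\mu(x,\bar x)^2\le\sigma^{-2}\En_\omega(x)$.
Letting $\sigma\to1$ finishes the proof.
\end{proof}

When all the $c_i$ coincide, the polytope need not be simple.

\begin{corollary}\label{hessian-cor}
Let $Q=Q(h)$ be any $n$-dimensional polytope, $n\ge2$, such that every $F_v=F_v(h)$ is a facet.
There is a unique symmetric matrix $H^Q$ with the following two properties.
First, for $u\ne v$,
\[
H^Q_{uv}=\frac{\vol_{n-2}(F_u\cap F_v)}{\|\nu_u\wedge\nu_v\|}
\]
if $F_u\cap F_v$ has dimension $n-2$, and $H^Q_{uv}=0$ otherwise.
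Second, $\sum_wH^Q_{vw}\nu_w=0$ for all $v$.
This matrix is $\CAT$-hyperbolic, and
\[
(H^Qh)_v=(n-1)\frac{\vol_{n-1}(F_v)}{\|\nu_v\|}.
\]
\end{corollary}

\begin{proof}
The second property determines the diagonal entries from the others, which gives uniqueness.
If $Q$ is simple, take the Hessian of $\Vol$ at $h$.
It has the two properties by \eqref{face-eq} and translation invariance, and the last formula is Euler's identity.
It equals $1/(n-2)!$ times the matrix of Theorem \ref{AF-th} with all $c_i=h$, so it is $\CAT$-hyperbolic.

In general, choose $h^k\to h$ such that each $Q(h^k)$ is simple and has the same facet normals as $Q$.
We check that the off-diagonal entries converge.
If $F_u\cap F_v$ has dimension $n-2$, then all other defining inequalities are strict on its relative interior, so $\vol_{n-2}(F_u(h^k)\cap F_v(h^k))$ tends to its volume.
Otherwise the sets $F_u(h^k)\cap F_v(h^k)$ are eventually empty or lie in arbitrarily small neighborhoods of a face of lower dimension, and their volumes tend to $0$.
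The diagonal entries then converge by the second property.
The limit is the required matrix, by Lemma \ref{basic-lemma}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{polytope-th}]
Apply Corollary \ref{hessian-cor} to $Q=P^\circ$, with $\nu_v=v$ and $h=\one$.
The off-diagonal entries of $H^Q$ are the weights $\omega_{uv}$ in \eqref{polytope-weights}, and $H^Q\one=(n-1)\mu$.
Lemma \ref{witness-lemma} gives the first inequality.

Now let $x_v=v\in\R^n$.
The relations $\sum_wH^Q_{vw}\,w=0$ imply $H^Q[x]=0$, and their sum gives $\sum_v\mu_v\,v=0$.
So \eqref{expand-eq} with $z=0$ shows that equality holds.

If $P=-P$, then $\mu_v=\mu_{-v}$.
For every $z\in X$ we have
\[
d(x_v,x_{-v})^2\le2d(x_v,z)^2+2d(x_{-v},z)^2 .
\]
Hence $\sum_v\mu_v\,d(x_v,x_{-v})^2\le4\Var_\mu(x)$, with equality for $x_v=v$.
This proves \eqref{symmetric-ineq} and its equality statement.
\end{proof}

\section{Planar graphs in a $\CAT$ space}\label{planar-sec}

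Theorems \ref{main-th} and \ref{gap-th} will follow from the next statement.

\begin{theorem}\label{planar-matrix-th}
Every hyperbolic Metzler matrix whose graph is planar is $\CAT$-hyperbolic.
\end{theorem}

We need two facts from the theory of the Colin de Verdi\`ere invariant \cite{CdV}.
They are usually stated for the matrix $-H$.
Part (1) rests on an argument of van der Holst \cite{vdH}; see also \cite[Section 13.10]{GR}.
Part (2) is the main theorem of \cite{LS1}.

\begin{theorem}[van der Holst; Lov\'asz and Schrijver]\label{nullspace-th}
Let $H$ be a Metzler matrix with exactly one positive eigenvalue, whose graph $G$ is planar and $3$-connected.
\begin{enumerate}
\item[$(1)$] The corank of $H$ is at most $3$.
\item[$(2)$] Suppose that the corank is $3$. Let $f_1,f_2,f_3$ be a basis of $\ker H$, and put $\nu_v=(f_1(v),f_2(v),f_3(v))$. Then all $\nu_v$ are nonzero. The points $\nu_v/\|\nu_v\|$, with adjacent ones joined by great circle arcs of length less than $\pi$, form an embedding of $G$ in the unit sphere.
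\end{enumerate}
\end{theorem}

Lov\'asz \cite{Lo} showed that the matrices in part (2) come from polytopes.
We include the argument, since we need the precise formula for the entries.

\begin{lemma}\label{corank-three-lemma}
In the situation of Theorem $\ref{nullspace-th}(2)$, we have $H=H^Q$ for a polytope $Q\subseteq\R^3$ with facet normals $\nu_v$.
In particular, $H$ is $\CAT$-hyperbolic.
\end{lemma}

\begin{proof}
By construction, $\sum_wH_{vw}\nu_w=0$ for all $v$.
The embedded graph divides the sphere into regions.
We look for vectors $y_R\in\R^3$, one for each region $R$, such that
\begin{equation}\label{jump-eq}
y_R-y_{R'}=H_{vw}\,\nu_v\times\nu_w
\end{equation}
whenever the edge $vw$ separates $R$ from $R'$, with $R$ on the side towards which $\nu_v\times\nu_w$ points.
The sum of these prescribed differences around a vertex $v$ is $\nu_v\times\sum_wH_{vw}\nu_w=0$.
The cycles around the vertices generate the cycle space of the dual graph, so such vectors exist.

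Define $\varphi(\xi)=\langle y_R,\xi\rangle$ for $\xi$ in the closed cone over $R$.
By \eqref{jump-eq}, $\varphi$ is a well-defined continuous function on $\R^3$.
Near a relative interior point of the sector spanned by $\nu_v$ and $\nu_w$, it equals $\max\{\langle y_R,\cdot\rangle,\langle y_{R'},\cdot\rangle\}$.
So $\varphi$ is convex along every segment that misses the rays through the $\nu_v$.
Such segments are dense, and hence $\varphi$ is convex.
It is therefore the support function of the polytope $Q=\conv\{y_R\}$.

The face of $Q$ with outer normal $\xi\neq0$ is the convex hull of those $y_R$ for which $\xi$ lies in the closed cone over $R$.
It is a point or a segment unless $\xi$ is a positive multiple of some $\nu_v$.
For $\xi=\nu_v$ it is two-dimensional.
Indeed, at least three edges leave $v$ in distinct directions, so the vectors $\nu_v\times\nu_w$ for $w$ adjacent to $v$ span $\nu_v^\perp$.
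As $|V|\ge4$, the polytope $Q$ is three-dimensional, and its facets $F_v$ have the normals $\nu_v$.
Its edges are the segments $F_v\cap F_w=[y_R,y_{R'}]$ from \eqref{jump-eq}, of length $H_{vw}\|\nu_v\wedge\nu_w\|$.
Thus $H$ has both defining properties of $H^Q$, and Corollary \ref{hessian-cor} applies.
\end{proof}

The next lemma deals with graphs that are not $3$-connected.

\begin{lemma}\label{separation-lemma}
Let $H$ be a hyperbolic Metzler matrix with planar graph $G$.
Suppose that $V$ is the disjoint union of sets $A$, $B$ and $Z$, where $A$ and $B$ are nonempty, $|Z|\le2$, and no edge joins $A$ to $B$.
If Theorem \ref{planar-matrix-th} holds for matrices of smaller size, then $H$ is $\CAT$-hyperbolic.
\end{lemma}

\begin{proof}
The matrix $H_{A\cup B}=H_A\oplus H_B$ is hyperbolic.
So one of its two blocks, say $H_B$, is negative semidefinite.
By Lemma \ref{basic-lemma}(c) it suffices to treat $H-\varepsilon I$ for $\varepsilon>0$.
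We may thus assume that $H_B$ is negative definite.

Write $H=H'+N$, where
\[
N=\begin{pmatrix}H_{ZB}H_B^{-1}H_{BZ}&H_{ZB}\\ H_{BZ}&H_B\end{pmatrix}
\]
is supported on $Z\cup B$, and $H'$ is the Schur complement of $H_B$, supported on $A\cup Z$.
Here $H_{ZB}$ and $H_{BZ}$ denote the rectangular blocks of $H$.
The matrix $N$ is negative semidefinite, and $H'$ is hyperbolic.
For large $c$,
\[
-H_B^{-1}=\sum_{k\ge0}c^{-k-1}(cI+H_B)^k .
\]
So the entries of $-H_B^{-1}$ are nonnegative, and vanish between different components of the graph of $H_B$.
It follows that $H'$ is a Metzler matrix.
Its graph is the subgraph of $G$ induced on $A\cup Z$, possibly with one more edge between the two vertices of $Z$.
That edge can appear only if these vertices are joined by a path through $B$.
Hence the graph of $H'$ is a minor of $G$, and is planar.
By hypothesis, $H'$ has a witness $p$ on $A\cup Z$.

We claim that $N[a]\le0$ for every $\CAT$ cone $C$ and all $a\in C^V$.
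We may assume that $C\ne\{0\}$.
Choose a unit vector $e\in C$.
If $Z=\{s,t\}$ has two elements, choose it so that $a_s=|a_s|e$.
Put $\theta_v=\angle(a_v,e)$, with $\theta_v=0$ if $a_v=0$, and let
\[
b_v=|a_v|(\cos\theta_v,\sin\theta_v)\in\R^2 .
\]
The triangle inequality for angles gives $\langle a_u,a_v\rangle\le\langle b_u,b_v\rangle$.
Equality holds if $u=v$, and also if $\{u,v\}=Z$.
All other entries of $N$ are nonnegative.
Therefore $N[a]\le N[b]\le0$, as claimed.
It follows that $p$, extended by zero, is a witness for $H$.
\end{proof}

In the remaining case we move the matrix while keeping its kernel, until an edge disappears or the corank grows.
Deformations that raise the corank were used by Lov\'asz and Schrijver \cite{LS2} to construct embeddings of graphs.
Here Proposition \ref{segment-prop} lets us carry the nonlinear inequality back to the starting point.

\begin{proof}[Proof of Theorem \ref{planar-matrix-th}]
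Let $H$ be a hyperbolic Metzler matrix with planar graph $G=(V,E)$ and corank $r$.
We use induction on $|V|$, then on $|E|$, and for a fixed graph, descending induction on $r$.

If $G$ is a complete graph on at most three vertices, then Lemma \ref{basic-lemma}(a) or Lemma \ref{cycle-lemma} applies.
Every other graph that is not $3$-connected has a separation as in Lemma \ref{separation-lemma}.
So we may assume that $G$ is $3$-connected, and in particular that $|V|\ge4$.
By Lemma \ref{basic-lemma}(a), we may also assume that $H$ has a positive eigenvalue.
By Theorem \ref{nullspace-th}(1) and Lemma \ref{corank-three-lemma}, only the case $r\le2$ is left.
Choose a basis of $\ker H$, and let $\nu_v\in\R^r$ be the vector of values of this basis at $v$.
We consider two cases.

\textsc{Case 1}: \emph{$\nu_v=0$ for some $v$.}
This includes the case $r=0$.
For $t\ge0$, let $H(t)$ be obtained from $H$ by adding $t$ to the entry $H_{vv}$.
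Its graph is $G$, and its kernel contains $\ker H$.

Suppose first that every $H(t)$ is hyperbolic.
If some $f\in\R^V$ had $f_v=0$ and $H[f]>0$, then for large $t$ the matrix $H(t)$ would be positive definite on the plane spanned by $f$ and the $v$-th coordinate vector.
So $H_{V\setminus\{v\}}$ is negative semidefinite, and Lemma \ref{basic-lemma}(a) applies.

Otherwise there is a largest $t_1$ for which $H(t_1)$ is hyperbolic.
The corank of $H(t_1)$ exceeds $r$.
For if it did not, $H(t_1)$ would be nondegenerate on $\R^V/\ker H$, and the signature of $H(t)$ would be constant near $t_1$.
By induction, $H(t_1)$ is $\CAT$-hyperbolic.
So is $H$, by Lemma \ref{basic-lemma}(b).

\textsc{Case 2}: \emph{$\nu_v\ne0$ for all $v$.}
Consider real unknowns $K_{uv}=K_{vu}$, one for each edge $uv\in E$, subject to
\[
\sum_{uv\in E}K_{uv}=0,\qquad
\sum_{w:\,vw\in E}K_{vw}\nu_w\in\R\nu_v\quad\text{for all }v\in V .
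\]
These are $1+(r-1)|V|\le|V|+1$ homogeneous linear equations.
Every vertex has degree at least $3$, so $|E|\ge3|V|/2\ge|V|+2$.
Hence there is a nonzero solution.
Put $K_{uv}=0$ for distinct nonadjacent $u,v$, and choose $K_{vv}$ so that $\sum_{w\in V}K_{vw}\nu_w=0$.
Then the kernel of $H(t)=H+tK$ contains $\ker H$ for all $t\in\R$.

The set of $t$ for which $H(t)$ is a hyperbolic Metzler matrix is closed.
It is bounded, since $K$ has off-diagonal entries of both signs.
Let $[t_-,t_+]$ be its component containing $0$.
If $t\in[t_-,t_+]$ and $H(t)$ has graph $G$ and corank $r$, then the graph and the signature are constant near $t$, so $t$ is an interior point.
Therefore $t_-<0<t_+$.
Moreover, each of $H(t_-)$ and $H(t_+)$ either has a proper subgraph of $G$ as its graph, or has graph $G$ and corank greater than $r$.
By induction, both are $\CAT$-hyperbolic.

The entry of $H(t)$ at an edge of $G$ is an affine function of $t$ that is positive at $0$ and nonnegative at $t_\pm$.
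So $H(t)$ has the connected graph $G$ for $t_-<t<t_+$.
By Proposition \ref{segment-prop}, $H=H(0)$ is $\CAT$-hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap-th}]
Replacing $\mu$ by $\lambda\mu$, we may assume that $\lambda=1$.
Let $L_\omega$ be the weighted Laplacian, that is, the symmetric matrix of the quadratic form $\En_\omega$ on $\R^V$.
Put
\begin{equation}\label{H-eq}
H=\diag(\mu)-L_\omega .
\end{equation}
This is a Metzler matrix whose graph is contained in $G$, and $H\one=\mu$.
If $f\in\R^V$ and $\sum_v\mu_vf_v=0$, then $H[f]=\Var_\mu(f)-\En_\omega(f)\le0$.
Thus $H$ is hyperbolic.
By Theorem \ref{planar-matrix-th} it is $\CAT$-hyperbolic, and Lemma \ref{witness-lemma} with $h=\one$ gives \eqref{poincare-ineq}.
\end{proof}

To obtain the comparison theorem, we use the duality between spectral gaps and configurations of maximal variance, as in \cite{SBXD}.

\begin{proof}[Proof of Theorem \ref{main-th}]
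We may add edges, and we may add vertices of measure zero placed anywhere in $X$.
So we may assume that $G$ is a maximal planar graph with at least four vertices.
Then $G$ is $3$-connected.

Fix $\varepsilon>0$ and put $\ell_{uv}=d(x_u,x_v)+\varepsilon$.
Among all families $y=(y_v)$ in $\R^{|V|}$ with $\|y_u-y_v\|\le\ell_{uv}$ for $uv\in E$, choose one that maximizes
\[
\Var_\mu(y)-\varepsilon\sum_{uv\in E}\|y_u-y_v\|^2 ,
\]
and translate it so that $\sum_v\mu_vy_v=0$.
The objective and the squared constraints are linear in the Gram matrix of $y$, which ranges over the cone of positive semidefinite matrices.
The constraints are strict at the zero matrix.
Hence there are Lagrange multipliers $\theta_{uv}\ge0$, which vanish unless $\|y_u-y_v\|=\ell_{uv}$, such that $y$ maximizes $\Var_\mu-\En_\omega$ among all families, where $\omega_{uv}=\theta_{uv}+\varepsilon$.
By homogeneity this maximum is $0$.
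In particular $\Var_\mu\le\En_\omega$ on $\R^V$, and Theorem \ref{gap-th} gives
\begin{equation}\label{final-ineq}
\Var_\mu(x)\le\sum_{uv\in E}\omega_{uv}\ell_{uv}^2
\le\En_\omega(y)+\varepsilon\sum_{uv\in E}\ell_{uv}^2
=\Var_\mu(y)+\varepsilon\sum_{uv\in E}\ell_{uv}^2 .
\end{equation}

Define $H$ by \eqref{H-eq}.
Its graph is $G$.
It is hyperbolic and $H[\one]=|\mu|>0$, so it has exactly one positive eigenvalue.
The negative semidefinite form $\Var_\mu-\En_\omega$ on $\R^V$ has the matrix $H-\mu\mu^{\mathsf T}/|\mu|$, and it vanishes on each coordinate $f$ of $y$.
Since $\sum_v\mu_vf_v=0$, this gives $Hf=0$.
By Theorem \ref{nullspace-th}(1), the vectors $y_v$ span a space of dimension at most $3$.
We may therefore regard $y$ as a family in $\R^3$.

These families stay bounded as $\varepsilon\to0$, because $G$ is connected.
A limit point $y\in(\R^3)^V$ satisfies $\|y_u-y_v\|\le d(x_u,x_v)$ for all $uv\in E$, and $\Var_\mu(y)\ge\Var_\mu(x)$ by \eqref{final-ineq}.
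Multiplying $y$ by a suitable number in $[0,1]$ makes the two variances equal.
\end{proof}

\end{document}
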